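# Self-similar asymptotics for inhomogeneous shear flows of the Boltzmann equation for hard spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a hard-sphere gas in simple shear whose distribution depends periodically on the coordinate across the flow. It obeys a Boltzmann equation in one space variable with a drift term, and the spatially constant solutions are the homoenergetic ones. We determine the long-time behavior of all solutions with bounded, rapidly decaying initial data. For every nonzero shear rate and every period, the temperature grows like $(\alpha t)^2$, where $\alpha$ is given by the Navier–Stokes viscosity. The rescaled distribution converges to a Maxwellian, uniformly in space and velocity. We assume neither smallness, nor closeness to equilibrium or to a homogeneous state, nor any a priori bound. Since the shear supplies energy, the relative entropy is not monotone. The proof uses instead polynomial bounds in terms of the mean distance traveled across the flow, and a rigidity property which requires no bound on energy or entropy.

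**Mathematical Subject Classification:** 35Q20, 82C40, 35B40, 76P05

## 1 Introduction

The density $F(t,x,v)\ge0$ of a dilute gas in $\mathbb R^3$ evolves by the Boltzmann equation
$$\partial_tF+v\cdot\nabla_xF=Q(F,F).\tag{1.1}$$
For hard spheres, in suitable units,
$$Q(f,f)=\int_{\mathbb R^3}\int_{S^2}|u|\,(f'f_*'-ff_*)\,d\sigma\,dv_*,\qquad u=v-v_*.$$
Here $d\sigma$ is the uniform probability measure, and $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
$$v'=\frac{v+v_*}2+\frac{|u|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|u|}2\sigma .$$
Collisions preserve mass, momentum and energy. We ask what becomes of such a gas when it is sheared indefinitely.

### 1.1 Homoenergetic solutions and existing results

Homoenergetic solutions have the form $F=f(t,v-L(t)x)$ with $L'+L^2=0$. They go back to Truesdell [25] and Galkin [15], and Cercignani [6] proved their existence. Simple shear is the case $L=Ke_1\otimes e_2$. We allow an additional periodic dependence on the coordinate across the flow,
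$$F(t,x,v)=f(t,\kappa x_2,v-Kx_2e_1),$$
where $1/\kappa$ is the period. This is the kinetic form of the Lees–Edwards boundary conditions of molecular dynamics [23], see also [8]. Equation (1.1) becomes
$$Df:=\partial_tf+\kappa v_2\partial_yf-Kv_2\partial_{v_1}f=Q(f,f),\qquad y\in\mathbb T=\mathbb R/\mathbb Z .\tag{1.2}$$

Most results concern solutions independent of $y$. For cutoff Maxwell molecules and a small drift, self-similar profiles were constructed by James, Nota and Velázquez [17] and shown to be attracting by Bobylev, Nota and Velázquez [3]. Kepka [21] proved these results without angular cutoff, again for a small drift. For hard potentials, the formal analysis in [18] predicts a Maxwellian profile whose temperature grows like a power of $t$, namely $t^2$ for hard spheres. Kepka [22] and Duan and Liu [13] confirmed this for data near a Maxwellian, when the initial temperature is high or the shear is weak.

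Spatially inhomogeneous solutions have been treated by perturbation. Duan and Liu [12] and Duan, Liu and Shen [14] proved stability of the self-similar profile for Maxwell molecules at small shear rates. Liu, Peng and Zou [24] treated small data for Maxwell molecules and soft potentials. These works leave open whether the homoenergetic asymptotics describes a sheared gas that starts far from any homoenergetic state. We show that it does for equation (1.2).

In one space variable there is a separate theory of large solutions without shear. Bony [4] introduced an interaction functional for discrete velocity models, and Cercignani [7] combined it with the entropy production to construct weak solutions. Strong solutions for truncated kernels were obtained by Biryuk, Craig and Panferov [1] and by Wynter [26]. Recently Zhu [27] proved, for hard spheres, that pointwise bounds propagate on every finite time interval for data of any size. The existence statement in Proposition 2.1 below is the counterpart of Zhu's theorem with shear. We prove it because we need a particular form of the estimates. Our contribution is the behavior as $t\to\infty$. In contrast to the conditional theory of Desvillettes and Villani [9] for the unforced equation, all uniform bounds are derived.

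### 1.2 Overview and main results

**Notation.** We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and
$$\|h\|_k=\operatorname*{ess\,sup}_{y,v}\ \langle v\rangle^k|h(y,v)| .$$
A function is *rapidly decaying* if all these norms are finite. An integral without domain is taken over those of the variables $y,v,v_*,\sigma$ that occur in it, and $f,f_*$ are evaluated at the same $(t,y)$. We set $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $M_{c,b}(v)=b^{-3}M((v-c)/b)$. The characteristics of $D$ solve $\dot y=\kappa v_2$, $\dot v=-Kv_2e_1$. They preserve $v_2$ and Lebesgue measure.

**The kernel and the viscosity.** We consider hard spheres throughout. Let $\mathcal L$ be the linearization of $Q$ at $M$. Let $\beta\in L^2(M\,dv)$ be the solution of $\mathcal L(\beta M)=-v_1v_2M$ which is orthogonal to $1,v,|v|^2$. The Chapman–Enskog viscosity at unit temperature is
$$\eta=\int v_1v_2\,\beta M\,dv>0 .$$

**Main result.** We use the following notion of solution.

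**Definition 1.1.** A *solution* is a function $f\ge0$ which satisfies (1.2) in distributions and for which $\|f(t)\|_k$ is locally bounded in $t\ge 0$ for every $k$.

Such a function is continuous in time with values in $L^1$, and absolutely continuous along almost every characteristic.

**Theorem 1.2.** *Let $K\ne0$ and $\kappa>0$. Let $f_0\ge0$ be rapidly decaying, with $\int f_0=1$ and $\int vf_0=0$. Then (1.2) has a unique global solution with datum $f_0$. Define the temperature $\lambda^2$ and the rescaled solution by*
$$\lambda(t)^2=\frac13\int|v|^2f(t),\qquad g(t,y,v)=\lambda(t)^3f(t,y,\lambda(t)v).$$

*(i) As $t\to\infty$, we have $\lambda(t)\to\infty$ and $\|g(t)-M\|_k\to0$ for every $k$.*

*(ii) We have $\lambda(t)/t\to\alpha:=\eta K^2/3$. Consequently, for every $k$,*
$$\big\|(\alpha t)^3f(t,y,\alpha t\,v)-M(v)\big\|_k\to0 .$$

*(iii) There is $C=C(f_0,K,\kappa)$ such that $\int_1^t r\,\|g(r)-M\|_{L^1}^2\,dr\le C\log t$ for $t\ge2$.*

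**Remark 1.3.** The normalization is no restriction. A change of the mass amounts to a change of $K$, $\kappa$ and the unit of time. A mean velocity $U$ is removed by passing to $f(t,y+\kappa U_2t,v+U-KtU_2e_1)$. The datum may be discontinuous and may contain vacuum. The limit in (ii) depends neither on the normalized datum nor on the period.

**Remark 1.4.** Part (iii) says that $g-M$ is of order $1/t$ in the mean. This is the order of the viscous stress, since $\lambda'=-\frac13K\lambda\int v_1v_2g$.

**Remark 1.5.** The proof uses that the cross section is constant and that $f$ varies only in the direction of the velocity gradient. It does not cover Maxwell molecules or dependence on $x_1,x_3$. One step is by compactness, so the time needed to reach the asymptotic regime is not explicit.

The mean free path of hard spheres does not depend on the temperature, so heating does not make (1.2) perturbative. The entropy production is bounded only in terms of the energy, which a priori may grow exponentially. That energy might be carried by a few fast particles, or by cold layers sliding past each other.

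We therefore measure time by $\tau=\iint|v_2|f\,dt$, the mean distance traveled across the flow. We prove that the energy and a weighted supremum norm grow at most polynomially in $\tau$. The total entropy production is then $O(\log\tau)$, so there are very long intervals on which it is almost zero. On these intervals the solution is close to a Maxwellian in $L^1$, and the supremum norm contracts exponentially in $\tau$. This overcomes the polynomial bound and brings the solution into a neighborhood of the Maxwellians which it never leaves.

Section 2 contains the well-posedness theory and the basic estimates. Section 3 proves part (i) of the theorem, and Section 4 proves parts (ii) and (iii).

## 2 Well-posedness of the modified Boltzmann equation

In this section and in Subsection 3.2, $K$ is any real number, and we only assume the conserved normalizations $\int f=1$ and $\int v_2f=0$. Constants depend only on $\kappa$ and on the exponent $k\ge12$ of the weight $\mu=\langle v\rangle^{-k}$. We put
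$$E=\int|v|^2f,\qquad H=\int f\log f,\qquad a=\int|v_2|f .$$
Then $E'=-2K\int v_1v_2f$, so $|E'|\le|K|E$. For a time interval $I$ let
$$\tau(I)=\int_Ia\,dt,\qquad N(I)=\int_I\!\int|u|ff_*,\qquad R(I)=\int_I\!\int|u|\,|f'f_*'-ff_*|,$$
$$\mathscr D(I)=\frac14\int_I\!\int|u|\,(f'f_*'-ff_*)\log\frac{f'f'_*}{ff_*}.$$
We omit $I$ when it is clear, and write $N\{\dots\}$ for the integral $N$ restricted to a set of pairs $(v,v_*)$. Note that $\int_I\|Q(f,f)\|_{L^1}\le R$.

For $b>0$ and $c\perp e_2$, the function
$$f^{c,b}(t,y,v)=b^3f(t/b,y,c+bv)\tag{2.1}$$
is a solution with shear rate $K/b$. This transformation leaves $\tau,N,R,\mathscr D$ unchanged on corresponding intervals.

**Proposition 2.1.** *Let $f_0\geq 0$ be rapidly decaying.*

*(i) There is a unique global solution with datum $f_0$.*

*(ii) For $s<t$ we have $H(t)+\mathscr D([s,t])\le H(s)$.*

*(iii) For each $k\ge12$ there is $K_k>0$ such that, if $|K|\le K_k$ and $I=[s,t]$, then*
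$$\sup_I\|f\|_k\le\|f(s)\|_k\exp\big(C(1+\tau(I)+\mathscr D(I))\big).$$

### 2.1 Estimate of the gain term

Write $Q(f,f)=Q^+(f,f)-\nu[f]f$, and let
$$\nu[h]=\int|u|\,h_*\,dv_*,\qquad J[h]=\int|u_2|\,h_*\,dv_*.$$
We use Carleman's representation [5],
$$Q^+(f,h)(v)=\frac1\pi\int_{\mathbb R^3}\frac{f(v+p)}{|p|}\int_{p^\perp}h(v+q)\,dq\,dp .\tag{2.2}$$
The measure in (2.2) is $\pi^{-1}\delta(p\cdot q)\,dp\,dq$, which is symmetric in $p$ and $q$. The next lemma shows that the loss term absorbs the gain term, up to a flux in the direction $e_2$.

**Lemma 2.2.** *Let $0\le f\le G\mu$ on $\mathbb R^3$, let $\Lambda\ge0$, and put $h=(f-\Lambda\mu)_+$. Then*
$$Q^+(f,f)\le\mu\big[(G/2+C\Lambda)\,\nu[f]+CG\,J[h]\big].$$

*Proof.* Fix $v$. Let $\Sigma=\{z:\langle z\rangle\le\varepsilon\langle v\rangle\}$ and $\tilde f=f1_{\Sigma^c}$. By symmetry,
$$Q^+(f,f)\le2G\,Q^+(f1_\Sigma,\mu)+Q^+(\tilde f,\tilde f).$$

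*Step 1.* If $z=v+p\in\Sigma$ and $q\perp p$, then $|p|\ge(1-\varepsilon)\langle v\rangle$ and
$$\langle v+q\rangle^2=\langle v\rangle^2-|z|^2+|q+z|^2\ge(1-\varepsilon^2)\langle v\rangle^2+|q+z|^2 .$$
Integration over $q\in p^\perp$ gives
$$2Q^+(f1_\Sigma,\mu)\le\frac4{k-2}(1-\varepsilon^2)^{1-k/2}(1-\varepsilon)^{-2}\mu\,\nu[f].$$
Since $k\ge12$, we can fix $\varepsilon=\varepsilon(k)$ so that the constant is at most $9/20$.

*Step 2.* We have $\tilde f\le A$ and $\tilde f\le h+B$, with $A=G\varepsilon^{-k}\mu(v)$ and $B=\Lambda\varepsilon^{-k}\mu(v)$. Let $0<\delta\le1/2$, and call $p$ transversal if $|p_2|>\delta|p|$. Let $\Omega$ be the set of pairs with $\delta|p|\le|q|\le|p|/\delta$ for which $p$ or $q$ is transversal.

On $\Omega^c$ we may assume $|q|\le|p|$, at the cost of a factor two. Then either $|q|<\delta|p|$, or neither vector is transversal. In the second case the projection of $e_2$ on $p^\perp$ has length at least $\sqrt3/2$, so $q$ lies in a strip of width $C\delta|p|$. For given $p$, the admissible $q$ therefore fill an area at most $C\delta|p|^2$. The contribution of $\Omega^c$ is at most $C\delta A\,\nu[f]$.

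On $\Omega$ we may assume that $p$ is transversal, and we use $\tilde f(v+p)\le h(v+p)+B$. In the term with $h$ we integrate first over $q$, and obtain at most $C\delta^{-3}A\,J[h]$. In the term with $B$ we integrate first over $p$, and obtain at most $C\delta^{-2}B\,\nu[f]$. It remains to choose $\delta$ with $C\delta\varepsilon^{-k}\le1/20$. ∎

### 2.2 Local solutions and uniqueness

Fix $k\ge12$. Until the end of Section 2 we only require $\|f\|_k$ to be locally bounded.

Let $h=f-\tilde f$ be the difference of two solutions. We test its equation with $\langle v\rangle^2\operatorname{sgn}h$, as in [10]. By conservation of energy, the collision terms contribute at most $\int|u|\langle v_*\rangle^2(f+\tilde f)_*|h|$. Hence
$$\frac d{dt}\int\langle v\rangle^2|h|\le C\big(|K|+\|f+\tilde f\|_{12}\big)\int\langle v\rangle^2|h| ,\tag{2.3}$$
which gives uniqueness.

For existence, let $Q_n^+,\nu_n$ correspond to the kernel $\min(|u|,n)$. The function $\min(r,n)/r$ is nonincreasing, and $|u|\ge|p|$ in (2.2). So Step 1 above holds for $Q^+_n,\nu_n$. Restricting (2.2) to $|q|\le|p|$ gives $Q^+(\tilde f,\tilde f)\le2A\nu[\tilde f]$. Moreover $\nu[\tilde f](v)\le CG$, because $|v-z|\le C\langle z\rangle$ outside $\Sigma$. Thus
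$$Q_n^+(f,f)\le\mu\big(G\nu_n[f]/2+CG^2\big),$$
with $C$ independent of $n$.

In particular the truncated operator is a bounded quadratic map for $\|\cdot\|_k$. The iteration $Df^{j+1}+\nu_n[f^j]f^{j+1}=Q_n^+(f^j,f^j)$ yields a nonnegative local solution $f_n$. Integrating along characteristics, we find that $G=\sup_{[0,t]}\|f_n\|_k$ satisfies
$$G\le\max(\|f_0\|_k,G/2)+Ct(|K|G+G^2).$$
Therefore $G\le2\|f_0\|_k$ up to a time depending only on $\|f_0\|_k$, $k$ and $K$. The truncation error tends to zero in $L^1(\langle v\rangle^2)$, uniformly on bounded sets for $\|\cdot\|_k$. The estimate (2.3), with this error as a source, shows that $f_n$ converges to a solution. This solution can be continued as long as $\|f\|_k$ stays bounded.

To prove the entropy inequality, let $f_\delta=f+\delta\mu$. Lemma 2.2 gives $Q^+(\mu,\mu)\le C\langle v\rangle\mu$, so $Df_\delta=Q(f_\delta,f_\delta)+O(\delta\langle v\rangle\mu)$. The entropy identity thus holds for $f_\delta$ with an error $O(\delta|\log\delta|)$. Fatou's lemma gives Proposition 2.1 (ii) on the interval of existence.

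### 2.3 Fluxes and numbers of collisions

For a function $h$ with $\|h\|_6$ bounded on $I$, put
$$m(h)=\sup_I\|h\|_{L^1},\qquad S(h)=\int_I\|Dh\|_{L^1}dt .$$
Let $w$ be a measurable function with $|w(z,z_*)|\le|z-z_*|$. We define $J_w[h]=\int w(v_2,v_{*2})h_*\,dv_*$ and denote its mean over $y$ by $\bar J_w[h]$. The choice $w=|z-z_*|$ gives $J$. The following lemma is a form of Bony's argument [4, 7].

**Lemma 2.3.** *Along almost every characteristic,*
$$\Big|\int_I(J_w[h]-\bar J_w[h])\,dt\Big|\le\kappa^{-1}\big(m(h)+S(h)\big).\tag{2.4}$$
*For a second function $\tilde h$,*
$$\Big|\int_I\!\int(J_w[h]-\bar J_w[h])\,\tilde h\Big|\le\kappa^{-1}\big(m(h)m(\tilde h)+m(h)S(\tilde h)+S(h)m(\tilde h)\big).\tag{2.5}$$
*For a solution $f$, along almost every characteristic,*
$$\int_I\nu[f]\,dt\ge|v_2|\,|I|-\frac1\kappa,\qquad\int_I\nu[f]\,dt\ge\frac{\tau}2-\frac{1+R}\kappa .\tag{2.6}$$

*Proof.* Let $\chi$ be the periodic function equal to $\frac12-y$ on $(0,1)$, so that $\chi'=\delta_0-1$. Write $w=(z-z_*)\psi$ with $|\psi|\le1$, and set
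$$W[h](t,y,v)=\iint\chi(y-y_*)\,\psi(v_2,v_{*2})\,h(t,y_*,v_*)\,dy_*dv_* .$$
Then $|W[h]|\le\frac12\|h\|_{L^1}$. Since $\psi$ does not involve $v_1$ or $v_{*1}$, we have in distributions
$$DW[h]=\kappa\,(J_w[h]-\bar J_w[h])+W[Dh].$$
Integration along a characteristic gives (2.4), and integration against $\tilde h$ gives (2.5).

For $h=f$ and $\psi=1$, conservation of mass gives $W[Df]=0$, while $\bar J_w[f]=v_2$. Since $\nu[f]\ge|J_w[f]|$, this proves the first inequality in (2.6). The second follows from (2.4) and
$$\bar J[f]\ge\max(|v_2|,\,a-|v_2|)\ge a/2 .\tag{2.7}$$
∎

We fix from now on $T_0=4+4/\kappa$. If $\tau(I)\ge T_0$ and $R(I)\le1$, then $\int_I\nu[f]\,dt\ge2$ on almost every characteristic.

Part (i) of the next lemma follows Cercignani's idea [7]. Parts (ii) and (iii) express that a fast particle can collide often only if entropy is produced, because the reverse collisions need two fast particles.

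**Lemma 2.4.** *The following holds on every interval $I$.*

*(i) $R\le2\sqrt{N\mathscr D}$ and $N+R\le C(1+\tau+\mathscr D)$.*

*(ii) Let $V>0$ and $m=\sup_I\int_{|v_2|>V}f$. Then*
$$N\{|u|\ge16V\}+\int_I\!\int_{|v_2|>17V}|v_2|f\le C\big[m(1+\tau+R)+\mathscr D+R\big].$$

*(iii) Let $V>|K|$, $\Gamma\ge2$ and $m=\sup_I\int_{|v|>V}f$. Then*
$$\int_I\!\int_{|v|\ge18V}\big(|Q(f,f)|+|v_2|f\big)\le C\Big[\Gamma m(1+\tau+R)+\frac{\mathscr D}{\log\Gamma}+\frac{|K|\tau}V\Big].$$

*Proof.* (i) The first inequality follows from Cauchy–Schwarz and $(x-x')^2\le\frac{x+x'}2(x-x')\log\frac x{x'}$. The pre-post collisional change of variables exchanges $|u|\sigma_2$ and $u_2$. Since $\int|\sigma_2|d\sigma=1/2$, it gives, together with (2.5),
$$\frac N2=\int_I\!\int|u_2|f'f'_*\le\int_I\!\int J[f]f+R\le2\tau+C(1+R).$$
We conclude by inserting $R\le2\sqrt{N\mathscr D}$.

For (ii) and (iii), let $0\le\zeta(v)\le1$ satisfy $|D\zeta|\le|v_2|$ and $m(\zeta f)\le m$. We use the inequality, familiar from [11],
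$$ff_*\le\Gamma f'f_*'+\frac2{\log\Gamma}(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}.$$
Changing variables and applying (2.5) with $S(\zeta f)\le R+\tau$, we get
$$\begin{aligned}N_\zeta:=\int_I\!\int|u||\sigma_2|\zeta'\zeta_*'ff_*&\le\Gamma\int_I\!\int J[\zeta f]\,\zeta f+\frac{8\mathscr D}{\log\Gamma}\\&\le C\Gamma m(1+\tau+R)+\frac{8\mathscr D}{\log\Gamma}.\end{aligned}\tag{2.8}$$
Suppose that for every pair in a set $\mathcal C$ we have $\zeta'\zeta'_*=1$ with $\sigma$-probability at least $3/4$. Then $\int|\sigma_2|\zeta'\zeta'_*d\sigma\ge1/4$ on $\mathcal C$, so $N\{\mathcal C\}\le4N_\zeta$.

(ii) Take $\zeta=1_{|v_2|>V}$ and $\Gamma=2$. Let $\mathcal C$ consist of the pairs with $|u|\ge16V$ or $|v_2|>17V$. Both $v_2'$ and $v'_{*2}$ are uniformly distributed on an interval of length $|u|$ containing $v_2$. If $|u|\ge16V$, each lies in $[-V,V]$ with probability at most $1/8$. For the remaining pairs in $\mathcal C$ this probability is zero. Hence $N\{\mathcal C\}\le4N_\zeta$. For $\tilde h=f1_{|v_2|>17V}$, (2.7) and (2.5) give
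$$\int_I\!\int|v_2|\tilde h\le\int_I\!\int\bar J[f]\,\tilde h\le N\{\mathcal C\}+C\big(m+mR+S(\tilde h)\big),\tag{2.9}$$
and $S(\tilde h)\le R$.

(iii) Take $\zeta=0$ for $|v|\le V$ and $\zeta=1$ for $|v|\ge2V$, with $|\nabla\zeta|\le1/V$. Let $\mathcal C=\{\max(|v|,|v_*|)\ge6V\}$. For such a pair, $|v'|^2$ and $|v'_*|^2$ are uniformly distributed on a subinterval of $[0,\infty)$ whose upper end is at least $36V^2$. Each is below $4V^2$ with probability at most $1/9$, so $N\{\mathcal C\}\le4N_\zeta$.

By conservation of energy, only pairs in $\mathcal C$ produce a speed $\ge9V$. Hence $\int_I\int_{|v|\ge9V}|Q(f,f)|\le2N\{\mathcal C\}$. Finally, (2.9) holds for $\tilde h=\zeta(v/9)f$, with $S(\tilde h)\le2N\{\mathcal C\}+|K|\tau/V$. ∎

### 2.4 Pointwise bounds and global existence

For $h\ge0$ and $I=[s,t]$ put
$$\omega(h)=m(h)+S(h)+\int_I\!\int|v_2|h .$$
Along a characteristic let $\mathcal I(r)=\int_r^t\nu[f]$. We claim that
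$$\int_s^te^{-\mathcal I(r)}|v_2|\,dr\le C,\qquad\int_s^te^{-\mathcal I(r)}J[h]\,dr\le C\omega(h).\tag{2.10}$$
Indeed, $e^{-\mathcal I(r)}\le Ce^{-|v_2|(t-r)}$ by (2.6), which gives the first bound. By (2.4) we have $\int_r^tJ[h]\le C\omega(h)(1+|v_2|(t-r))$, and an integration by parts gives the second.

Since $|D\mu|\le k|K||v_2|\mu$, the function $h=(f-\Lambda\mu)_+$ satisfies
$$|Dh|\le\big(|Q(f,f)|+k|K||v_2|f\big)1_{h>0}.\tag{2.11}$$

**Lemma 2.5.** *There are $\varepsilon_k,C_k>0$ with the following property. Let $I=[s,t]$ and $h=(f-\Lambda\mu)_+$, and assume $|K|+\omega(h)\le\varepsilon_k$. Then*
$$\sup_I\|f\|_k\le\max(2\|f(s)\|_k,\,C_k\Lambda).\tag{2.12}$$
*If also $\tau(I)\ge T_0$ and $R(I)\le1$, then*
$$\|f(t)\|_k\le\max\big(\tfrac34\|f(s)\|_k,\,C_k\Lambda\big).\tag{2.13}$$

*Proof.* Let $G=\sup_I\|f\|_k$. By Lemma 2.2, $\phi=f/\mu$ satisfies
$$D\phi+\nu[f]\phi\le(G/2+C\Lambda)\nu[f]+CG\,J[h]+k|K||v_2|G .$$
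For small $\varepsilon_k$, (2.10) gives, along almost every characteristic,
$$\phi(t)\le e^{-\mathcal I(s)}\|f(s)\|_k+(1-e^{-\mathcal I(s)})(G/2+C\Lambda)+G/20 .$$
The same holds with $t$ replaced by any time in $I$. Hence $G\le\max(\frac{20}{19}\|f(s)\|_k,C\Lambda)$, which proves (2.12). Under the additional assumptions $\mathcal I(s)\ge2$. Then $\|f(t)\|_k\le0.62\,G+C\Lambda\le\frac23\|f(s)\|_k+C\Lambda$, which implies (2.13). ∎

We call an interval with $\tau(I)=T_0$ a *window*.

**Lemma 2.6.** *There is $\delta_k>0$ such that (2.12) and (2.13) hold on every window on which $|K|$, $\mathscr D$ and $m(h)$ are at most $\delta_k$.*

*Proof.* Write $\delta=\delta_k$. Lemma 2.4 (i) gives $R\le C\sqrt\delta$, so $S(h)\le C\sqrt\delta$ by (2.11). Let $V=\delta^{-1/2}T_0/|I|$. At some time in $I$ we have $a=T_0/|I|$, and the distribution of $v_2$ changes by at most $R$ in $L^1$ during $I$. By Markov's inequality, $\sup_I\int_{|v_2|>V}f\le C\sqrt\delta$. Lemma 2.4 (ii) then yields
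$$\int_I\!\int|v_2|h\le17V|I|\delta+C\sqrt\delta\le C\sqrt\delta .$$
So Lemma 2.5 applies when $\delta$ is small. ∎

*Proof of Proposition 2.1.* Let $|K|$ be small. Split $I$ into at most $C(1+R+\tau)$ intervals on each of which $R+\tau$ is small. On each of them, let $\Lambda$ be the value of $\|f\|_k$ at the left endpoint. Then $h$ vanishes initially, so $\omega(h)\le C(R+\tau)$ by (2.11). By (2.12), the norm grows at most by a fixed factor on each piece. Lemma 2.4 (i) gives (iii) on the interval of existence.

Since Maxwellians minimize $H$ at given mass and energy,
$$\mathscr D([0,t])\le H(0)+\tfrac32\log E(t)+C .\tag{2.14}$$
Also $a\le\sqrt E$ and $E(t)\le E(0)e^{|K|t}$. Thus $\|f\|_k$ stays bounded on bounded intervals, and the solution is global. A general $K$ is reduced to a small one by (2.1). By uniqueness, the solutions obtained for different $k$ coincide. ∎

## 3 Self-similar asymptotics

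We now prove Theorem 1.2 (i). We first derive polynomial bounds in terms of $\tau$. We then describe solutions with small entropy production, and finally combine the two results.

### 3.1 Polynomial bounds

Let $f$ be the solution in Theorem 1.2. By (2.1) with $c=0$ we may assume $0<|K|\le\min(K_{12},\delta_{12})$. Here and in Subsection 3.3, constants may also depend on $f_0$ and $K$.

**Proposition 3.1.** *Let $\tau(t)=\tau([0,t])$. Then $\tau(t)\to\infty$ as $t\to\infty$, and*
$$E(t)+\|f(t)\|_{12}\le C(1+\tau(t))^C,\qquad\mathscr D([0,t])\le C\log(2+\tau(t)).$$

*Proof.* Fix $t$, and let $\tau=\tau(t)$ and $\bar E=2+\sup_{[0,t]}E$. By (2.14), $\mathscr D([0,t])\le C\log\bar E$.

*Step 1. There is $p$, independent of $t$, such that*
$$\sup_{[0,t]}\|f\|_{12}\le C\bar E^{\,p}.\tag{3.1}$$
Take $k=12$. Jensen's inequality and $H\le H(0)$ give $\int f\log_+(f/\mu)\le C\log\bar E$ on $[0,t]$. For $\Lambda=\bar E^{\,q}$ we obtain $\|(f-\Lambda\mu)_+\|_{L^1}\le C/q$. Fix $q$ so that this is at most $\delta_{12}$.

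Divide $[0,t]$ into windows and a last interval with $\tau\le T_0$. On a window with $\mathscr D\le\delta_{12}$, Lemma 2.6 shows that $\max(\|f\|_{12},C_{12}\Lambda)$ does not increase from one endpoint to the other. On any other window, Proposition 2.1 (iii) bounds its growth by a factor $e^{C\mathscr D}$. On the last interval the factor is at most $e^{C(1+\mathscr D)}$. The product of all factors is at most $C\bar E^C$. The same argument applies to every earlier time, and (3.1) follows.

Since $\int_{|v_2|\le r}f\le Cr\|f\|_{12}$, we have $a\ge c/\|f\|_{12}$ with $c>0$. Hence
$$t\le C\tau\bar E^{\,p}.\tag{3.2}$$

*Step 2. If $\bar E\ge(1+\tau)^{10}$, then $\bar E\le C$.* Fix $k\ge20p+36$. We may assume that $\bar E$ is large, depending on $k$. Apply Lemma 2.4 (iii) on $[0,t]$ with
$$V=\bar E^{3/5},\qquad\Gamma=\bar E^{1/10}.$$
Here $m\le\bar E^{-1/5}$, and $1+\tau+R\le C\bar E^{1/10}$ by Lemma 2.4 (i). Moreover $\mathscr D/\log\Gamma\le C$. Therefore
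$$\int_0^t\!\int_{|v|\ge18V}\big(|Q(f,f)|+|v_2|f\big)\le C .\tag{3.3}$$

Let $\mu_V=\langle v/(18V)\rangle^{-k}$ and $\Lambda=2^{k/2}\sup_{[0,t]}\|f\|_0$. Then $h=(f-\Lambda\mu_V)_+$ is supported in $\{|v|\ge18V\}$, so $m(h)\le\bar E^{-1/5}$. Pass to $f^{0,18V}$. This turns $\mu_V$ into $\mu$, makes the shear rate small, and does not change $\omega(h)$. By (2.11) and (3.3), $[0,t]$ splits into a bounded number of intervals on which (2.12) applies. Since $f_0\le\|f_0\|_k\,\mu_V$, we obtain $f\le C\bar E^{\,p}\mu_V$ on $[0,t]$. Consequently
$$\int_{|v|>\bar E^{7/10}}|v|^2f\le C\bar E^{\,p+7/2-k/10}.$$
By (3.2) and the choice of $k$, the integral of the left side over $[0,t]$ is bounded. We split $E'=-2K\int v_1v_2f$ at the speed $\bar E^{7/10}$ and find
$$\bar E\le C+2|K|\bar E^{7/10}\tau\le C(1+\bar E^{4/5}).$$
Hence $\bar E\le C$.

In all cases $\bar E\le C(1+\tau)^{10}$. The proposition follows from (3.1), (2.14) and (3.2). ∎

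### 3.2 Solutions with small entropy production

The next statement is invariant under (2.1). It involves no bound on the energy, the entropy or the shear rate.

**Proposition 3.2.** *For every $\delta>0$ there are $T,d>0$, depending only on $\delta$ and $\kappa$, with the following property. Let $f$ be a solution with any shear rate $K$, such that $\tau([s,t])\ge T$ and $\mathscr D([s,t])\le d$. Then there are $b>0$ and $c\perp e_2$ with*
$$\|f(s)-M_{c,b}\|_{L^1}\le\delta,\qquad|K|\le\delta b .$$

We first treat functions of the velocity alone.

**Lemma 3.3.** *Let $0\le\varphi_n\in L^1(\mathbb R^3)$ converge narrowly to a probability measure $P$ which is not a Dirac mass. Assume that $\int|u|\,|\varphi_n'\varphi_{n*}'-\varphi_n\varphi_{n*}|\to0$. Then $P$ is a Maxwellian, and the convergence holds in $L^1$.*

*Proof.* We pass to the limit with the weight $\min(|u|,1)$. It follows that $P\otimes P$ is invariant under rotations of $v-v_*$ at fixed $v+v_*$. If $p\perp q$, then $|p-q|=|p+q|$, so this invariance gives $\hat P(p)\hat P(q)=\hat P(p+q)$. Thus the coordinates are independent in every orthonormal frame, and $P$ is an isotropic Gaussian [19]. It is nondegenerate by assumption.

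Let $Q_0^+$ be the gain operator with kernel $1$. Since $P$ has no atoms, the weight $|u|$ can be removed from the hypothesis. Hence $\varphi_n-Q_0^+(\varphi_n,\varphi_n)\to0$ in $L^1$. Let $\psi_n$ be the part of $Q_0^+(\varphi_n,\varphi_n)$ coming from $|u|\ge\varepsilon$. By bilinearity,
$$\lim_{\varepsilon\to0}\limsup_n\|\varphi_n-Q_0^+(\psi_n,\psi_n)\|_{L^1}=0 .$$
The function $\psi_n$ is a mixture of uniform measures on spheres of radius at least $\varepsilon/2$, so $|\hat\psi_n(\xi)|\le C_\varepsilon\langle\xi\rangle^{-1}$. Bobylev's formula [2], with $\xi_\pm=(\xi\pm|\xi|\sigma)/2$, gives
$$\big|\widehat{Q_0^+(\psi_n,\psi_n)}(\xi)\big|\le C_\varepsilon\int\langle\xi_+\rangle^{-1}\langle\xi_-\rangle^{-1}d\sigma\le C_\varepsilon\langle\xi\rangle^{-2}.$$
So $Q_0^+(\psi_n,\psi_n)$ is bounded in $H^{1/4}$. Together with tightness, this makes $(\varphi_n)$ relatively compact in $L^1$. ∎

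*Proof of Proposition 3.2.* Consider solutions $f_n$ on $[0,t_n]$, with shear rates $K_n$, such that $\tau=n$ and $\mathscr D\le n^{-2}$. It suffices to find a subsequence and transformations (2.1) after which $K_n\to0$ and $f_n(0)$ converges in $L^1$ to some $M_{c,b}$ with $c\perp e_2$.

By Lemma 2.4 (i), $R([0,t_n])\to0$. Let $f_n^0$ solve $Df_n^0=0$ with datum $f_n(0)$. On $[0,t_n]$ we have
$$m(|f_n-f_n^0|)+S(|f_n-f_n^0|)\to0 .\tag{3.4}$$

*Step 1. The component $v_2$.* Choose the scale so that $\tau([0,1])=1$. By Markov's inequality and (3.4), $\int_{|v_2|>V}f_n\le1/V+o(1)$, uniformly in time. Lemma 2.4 (ii), with a large fixed $V$, gives for large $n$
$$\tau(I)\le17V|I|+\tfrac12(1+\tau(I))\qquad\text{for all }I\subset[0,t_n].$$
Hence $t_n\to\infty$ and
$$\tau(I)+N(I)\le C(1+|I|).\tag{3.5}$$
Applying Lemma 2.4 (ii) again, we obtain on every fixed interval $[0,T]$ and for every $V$
$$\limsup_n\Big(N\{|u|\ge16V\}+\int_0^T\!\!\int_{|v_2|>17V}|v_2|f_n\Big)\le\frac{C(1+T)}V .\tag{3.6}$$
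Along a subsequence, the law of $v_2$ under $f_n(0)$ converges to a probability measure $\varrho$. By (3.4) and (3.6),
$$\int z\,d\varrho=0,\qquad\int|z|\,d\varrho=1 .$$
Fix $\varepsilon>0$ such that $(\varepsilon,\infty)$ and $(-\infty,-\varepsilon)$ both have positive $\varrho$-measure.

*Step 2. The shear rate and the other components.* Take two independent particles with initial law $f_n(0)$, moving along characteristics. We say that they meet when their positions in $\mathbb T$ agree. For fixed velocities, the map from $(t,y)$ to the two initial positions has Jacobian $\kappa|u_2|$. Hence, for $\gamma\ge0$,
$$\mathbb E\sum_{\text{meetings }t\in[0,T]}\gamma(v(t),v_*(t))=\kappa\int_0^T\!\!\int|u_2|\,\gamma\,f_n^0f_{n*}^0 .$$
Let $\gamma$ be the indicator of the set where $|u|\ge16V$ and $|v_2|,|v_{*2}|\le V$. By (2.5) and (3.4), we may replace $f_n^0$ by $f_n$ on the right, with an error $o(1)$. By (3.6), the upper limit of the left side is then at most $C(1+T)/V$.

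A pair meets at least $\kappa|u_2|T-1$ times. The values of $u_1$ at the successive meetings form an arithmetic progression with step $\pm K_n/\kappa$. Suppose that $|K_n|\ge K_*>0$ along a subsequence. Then at most $1+32\kappa V/K_*$ meetings have $|u|<16V$. The pairs with $|u_2|\ge\varepsilon$ and $|v_2|,|v_{*2}|\le V$ have probability at least $c_0>0$, for all large $V$ and $n$. Therefore
$$c_0\,(\kappa\varepsilon T-2-32\kappa V/K_*)\le C(1+T)/V .$$
This fails if we take first $V$ and then $T$ large. So $K_n\to0$.

Now let $T=1/(\kappa\varepsilon)$. Every pair with $|u_2|\ge\varepsilon$ meets in $[0,T]$, and $|u(t)-u(0)|\le|K_nu_2|T$. Thus
$$\limsup_n\ \mathbb P\big(|u_2|\ge\varepsilon,\ |u(0)|\ge17V\big)\le C/V .$$
Let $v^\pm$ be further independent initial velocities, conditioned on $\pm v_2^\pm>\varepsilon$. The last estimate shows that $v^+-v^-$ is tight. It also shows that $v-v^-$ is tight on $\{v_2\ge0\}$, and that $v-v^+$ is tight on $\{v_2<0\}$. Hence $v-v_*$ is tight. We translate $v_1$ and $v_3$ by their medians and pass to a subsequence. The velocity marginals of $f_n(0)$ then converge narrowly to a probability measure $P$. By Step 1, $P$ is not a Dirac mass.

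*Step 3. Velocity averages become constant in $y$.* Fix $\phi\in C_c^1(\mathbb R^3)$. We show that
$$\int\theta(y)\phi(v)f_n(0)\to0,\tag{3.7}$$
uniformly over measurable $\theta$ with $|\theta|\le1$ and mean zero. Constants in this step may depend on $\phi$.

Let $w(z)=(|z|-\frac14)_+$ and $j=w*\varrho$, and let $J_w$ correspond to $w(z-z_*)$. The function $j$ is Lipschitz, and $j\ge1/4$ as in (2.7). Let $\Psi$ solve $D\Psi=0$ with $\Psi(0)=\theta(y)\phi(v)/j(v_2)$, and fix $T\ge2$. By Step 1, $\bar J_w[f_n]\to j$ in $L^1(0,T)$, locally uniformly in $v_2$. We use successively (3.4), then (2.5) with $\tilde h=\Psi f_n$, and then the pre-post collisional change of variables with $R\to0$:
$$\begin{aligned}T\int\theta\phi f_n(0)&=\int_0^T\!\!\int\bar J_w[f_n]\,\Psi f_n+o(1)\\&=\int_0^T\!\!\int w(u_2)\,\Psi f_nf_{n*}+O(1)\\&=\int_0^T\!\!\int w(|u|\sigma_2)\,\Psi(t,y,v')\,f_nf_{n*}+O(1).\end{aligned}$$
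For large $n$, the terms $O(1)$ are bounded independently of $T$.

The last $\sigma$-integral vanishes unless $|u|\ge1/4$. It has the form
$$\int_{-1}^1\theta\big(y_0-\tfrac12\kappa t|u|\sigma_2\big)\,\Phi(\sigma_2)\,d\sigma_2 ,$$
where $y_0$ does not depend on $\sigma$. The function $\Phi$ is $\frac12w(|u|\sigma_2)$ times the average of the transported $\phi/j$ over a circle of latitude. When $|K_n|T\le1$, we have $|\Phi|\le C|u|$, and the total variation of $\Phi$ is at most $C|u|^2$. Since $\theta$ has a bounded primitive, an integration by parts bounds the integral by $C|u|\min(1,1/t)$. By (3.5),
$$\limsup_n\,\sup_\theta\Big|\int\theta\phi f_n(0)\Big|\le\frac{C\log T}T .$$
Letting $T\to\infty$ proves (3.7). By duality, $\int\phi f_n(0)\,dv\to\int\phi\,dP$ in $L^1(\mathbb T)$. The same proof applies with $0$ replaced by any times $s_n\in[0,1]$.

*Step 4. Conclusion.* Choose $s_n\in[0,1]$ at which $\int|u||f_n'f_{n*}'-f_nf_{n*}|\to0$. Step 3 and $\int f_n=1$ also give $\int f_n(s_n)\,dv\to1$ in $L^1(\mathbb T)$. We use a countable dense family of test functions $\phi$ and extract a subsequence. Then, for almost every $y$, the functions $f_n(s_n,y,\cdot)$ satisfy the assumptions of Lemma 3.3.

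So $P=M_{c,b}$, with $c_2=\int z\,d\varrho=0$, and $f_n(s_n)\to M_{c,b}$ in $L^1(\mathbb T\times\mathbb R^3)$. By (3.4) and $K_n\to0$, $f_n(0)$ has the same limit. ∎

### 3.3 Convergence to the Maxwellian

Let
$$\mathcal H(t)=\int g\log\frac gM=H(t)+3\log\lambda(t)-\int M\log M .$$
Then $\|g-M\|_{L^1}^2\le2\mathcal H$. Since $|\lambda'|\le|K|\lambda/2$, Proposition 2.1 (ii) gives, for $s<t$,
$$\mathcal H(t)+\mathscr D([s,t])\le\mathcal H(s)+\tfrac32|K|(t-s),\qquad\lambda(t)^3\ge e^{-\mathcal H(s)}\lambda(s)^3 .\tag{3.8}$$
On bounded sets for $\|\cdot\|_{12}$, the entropy and the moments of order at most two are continuous for $L^1$ convergence. This has the following consequence.

(∗) *If $\|g(t)\|_{12}$ is bounded by a given constant and $g(t)$ is sufficiently close in $L^1$ to some Maxwellian, then $\mathcal H(t)$ is as small as we wish.*

*Proof of Theorem 1.2 (i).* *Step 1. There are times $s_n$ and a constant $G_0$ with*
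$$\|g(s_n)\|_{12}\le G_0,\qquad\mathcal H(s_n)\to0,\qquad\lambda(s_n)\to\infty .\tag{3.9}$$
Divide the interval $\{t:\tau(t)\le n^4\}$ into $n^3$ intervals with $\tau=n$. By Proposition 3.1, one of them, $I_n$, satisfies $\mathscr D(I_n)\le Cn^{-3}\log n$. By Lemma 2.4 (i), $R(I_n)\to0$. Let $I_n'$ be the initial part of $I_n$ with $\tau=n/2$.

Proposition 3.2, applied at the left endpoint of $I_n$, provides $c_n$ and $b_n$. Let $f_n=f^{c_n,b_n}$, with that endpoint as origin of time, and keep the names of the intervals. Then $f_n(0)\to M$ in $L^1$ and $K_n=K/b_n\to0$. In particular $b_n\to\infty$. Chebyshev's inequality gives $b_n+|c_n|\le C\sqrt E$, so Proposition 3.1 implies
$$\|f_n(0)\|_{12}\le Cn^C .$$

Since $R(I_n)\to0$, we have
$$\sup_{t\in I_n'}\|f_n(t)-M(v+K_ntv_2e_1)\|_{L^1}\to0 .$$
Proposition 3.2 also applies at every $t\in I_n'$. So the $L^1$ distance from $f_n(t)$ to the set of Maxwellians tends to zero, uniformly on $I_n'$. For each $r\ne0$, the Gaussian $M(v+rv_2e_1)$ has positive distance from that set. Hence $K_nt$ cannot take the value $r$ on $I_n'$ when $n$ is large. It follows that $K_nt\to0$ and $\|f_n(t)-M\|_{L^1}\to0$, uniformly on $I_n'$.

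For $\Lambda=\|M\|_{12}$ we have $(f_n-\Lambda\mu)_+\le|f_n-M|$. Thus, for large $n$, Lemma 2.6 applies on $\lfloor n/(2T_0)\rfloor$ consecutive windows in $I_n'$. At the end of the last one,
$$\|f_n\|_{12}\le\max\big(Cn^C(3/4)^{\lfloor n/(2T_0)\rfloor},\,C_{12}\Lambda\big)\le C .$$
At that time the mean velocity of $f_n$ therefore tends to $0$ and its temperature to $1$. Returning to the original variables, we obtain (3.9).

*Step 2. Windows near equilibrium.* Fix $k\ge12$. Suppose that $\mathcal H(s)$ and $1/\lambda(s)$ are small, depending on $k$. By (3.8), as long as $t-s$ is small, $g(t)$ is close to $M$ in $L^1$ and $a(t)\ge\lambda(s)/2$. The window $[s,s']$ starting at $s$ therefore satisfies
$$s'-s\le2T_0/\lambda(s).\tag{3.10}$$
On this window $\lambda/\lambda(s)$ is close to $1$, and $\mathscr D$ is small by (3.8). We apply Lemma 2.6 to $f^{0,\lambda(s)}$ with $\Lambda=\|M\|_k$. This gives a constant $G_k$ such that
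$$\sup_{[s,s']}\|g\|_k\le\max(3\|g(s)\|_k,G_k),\qquad\|g(s')\|_k\le\max\big(\tfrac45\|g(s)\|_k,G_k\big).\tag{3.11}$$

*Step 3. The solution stays near equilibrium.* We may assume $G_0\ge G_{12}$. Fix a small $\delta>0$. By Proposition 3.2 and (∗), there are $d>0$ and a multiple $T$ of $T_0$ such that
$$\|g(s)\|_{12}\le G_0,\quad\tau([s,t])=T,\quad\mathscr D([s,t])\le d\qquad\Longrightarrow\qquad\mathcal H(s)\le\delta/2 .$$
Take $n$ large. By (3.8) and (3.9), $\lambda$ is as large as we wish on $[s_n,\infty)$.

Suppose that $s\ge s_n$ satisfies $\|g(s)\|_{12}\le G_0$ and $\mathcal H(s)\le\delta$, and define $t$ by $\tau([s,t])=T$. We apply Step 2 and (3.8) on the $T/T_0$ successive windows. This gives $\|g(t)\|_{12}\le G_0$ and
$$\tfrac32|K|(t-s)\le\min(d,\delta/2).$$
If $\mathscr D([s,t])\ge d$, then $\mathcal H(t)\le\mathcal H(s)$ by (3.8). Otherwise $\mathcal H(s)\le\delta/2$. In both cases $\mathcal H(t)\le\delta$, and $\mathcal H\le2\delta$ on $[s,t]$.

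By induction, $\mathcal H\le2\delta$ on $[s_n,\infty)$. Since $\delta$ was arbitrary, $\mathcal H(t)\to0$, and we have also shown $\lambda(t)\to\infty$. For every $k$, (3.11) now holds on all sufficiently late windows. Therefore
$$\sup_{t\ge0}\|g(t)\|_k<\infty\qquad\text{for every }k.\tag{3.12}$$

*Step 4. Uniform convergence.* Consider a window $[s,s']$ with $s\to\infty$. Put $\tilde f=f^{0,\lambda(s)}$ and $h=\tilde f-M$. In these variables the window has bounded length by (3.10), and the shear rate tends to zero. We have
$$Dh+\nu[\tilde f]h=Q^+(h,\tilde f+M)-\nu[h]M-DM .$$
By (2.2) and (3.12), the right side is bounded in modulus by
$$C\int\big(|u|^{-1}+\langle v_*\rangle\big)|h_*|\,dv_*+o(1).$$
The regions $|u_2|<\varepsilon$ and $\langle v_*\rangle>1/\varepsilon$ contribute at most $C\varepsilon$, uniformly in $v$. The rest is at most $C\varepsilon^{-2}J[|h|]$.

Step 3, (3.8) and Lemma 2.4 (i) give $\omega(|h|)\to0$. We integrate along characteristics, using (2.10) and $\int\nu[\tilde f]\,dt\ge2$. Since $\lambda/\lambda(s)\to1$ on the window and $\varepsilon$ is arbitrary,
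$$\|g(s')-M\|_0\le e^{-2}\|g(s)-M\|_0+o(1).$$
Every large time is the right endpoint of a window, so $\|g(t)-M\|_0\to0$. Interpolation with (3.12) gives convergence in every norm $\|\cdot\|_k$. ∎

## 4 Application to viscous heating

We now determine the growth of $\lambda$. Let
$$h=g-M,\qquad\epsilon=K/\lambda,\qquad P_{12}=\int v_1v_2g,$$
and introduce the time $s$ by $ds=\lambda\,dt$. Then
$$\frac{d\lambda}{ds}=-\frac K3P_{12},\tag{4.1}$$
$$\partial_sg+\kappa v_2\partial_yg=\epsilon v_2\partial_{v_1}g-\frac{\epsilon P_{12}}3\operatorname{div}_v(vg)+Q(g,g).\tag{4.2}$$

Write $|h|_j=\int\langle v\rangle^j|h|\,dv$. Let $\Pi$ be the projection onto the span of $M,vM,|v|^2M$ which preserves mass, momentum and energy. Gualdani, Mischler and Mouhot [16, Theorem 4.2] proved that $e^{t\mathcal L}(1-\Pi)$ decays exponentially in $L^1(\langle v\rangle^jdv)$ for every $j>2$. We use the resulting estimate
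$$|(1-\Pi)h|_j\le C_j|\mathcal Lh|_j .\tag{4.3}$$

**Lemma 4.1.** *For $t\ge0$,*
$$\int_0^t\lambda\int_{\mathbb T}|h|_4^2\,dy\,dr\le C\Big(1+\mathscr D([0,t])+\int_0^t\frac{dr}{\lambda}\Big).$$

*Proof.* It suffices to consider large times. Let $d(s,y)$ be the entropy production of $g(s,y,\cdot)$, so that $\iint d\,dy\,ds=\mathscr D$. The Cauchy–Schwarz argument of Lemma 2.4 (i), together with (3.12), gives $|Q(g,g)|_4\le C\sqrt d$. We have $Q(g,g)=\mathcal Lh+Q(h,h)$. By Theorem 1.2 (i),
$$|Q(h,h)|_4\le C|h|_4|h|_6=o(1)|h|_4,$$
uniformly in $y$.

Let $\phi_0=1$, $\phi_i=v_i$ for $i=1,2,3$, and $\phi_4=(|v|^2-3)/\sqrt6$. The functions $w_i=\int\phi_ih\,dv$ have mean zero on $\mathbb T$. By (4.3), $h^\perp=(1-\Pi)h$ satisfies
$$|h^\perp|_4\le C\sqrt d+o(1)|w| .\tag{4.4}$$

To control $w$ we use a compensating functional in the manner of Kawashima [20]. The four functions $v_2\phi_j$, $1\le j\le4$, are linearly independent modulo collision invariants. Hence there are polynomials $q_1,\dots,q_4$ of degree at most three, orthogonal to all $\phi_j$ in $L^2(M\,dv)$, such that
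$$\int q_i\,v_2\phi_jM\,dv=\delta_{ij},\qquad 0\le j\le4 .$$
Put $q_0=v_2/2$. Let $W_i$ be the primitive of $w_i$ with mean zero, and define the bounded function
$$\mathcal G(s)=\sum_{i=0}^4\int W_i\,q_i\,h .$$
By (4.2) and (3.12), $\partial_sW_i$ equals $-\kappa\int v_2\phi_ih\,dv$ minus its mean, up to $O(\epsilon)$. Likewise,
$$\partial_s\int q_ih\,dv=-\kappa\,\partial_y\int v_2q_ih\,dv+O(\sqrt d+|\epsilon|).$$
We insert $h=\sum_j w_j\phi_jM+h^\perp$ and integrate by parts in $y$. With $\|\cdot\|$ the norm of $L^2(\mathbb T)$, this gives
$$\frac{d\mathcal G}{ds}\ge\kappa\int_{\mathbb T}\Big(\sum_{i=1}^4w_i^2+\frac{w_0^2}2+\frac{w_0w_4}{\sqrt6}-\frac{w_2^2}2\Big)dy-C\big\||h|_4\big\|\,\big\||h^\perp|_4+\sqrt d+|\epsilon|\big\| .$$
The quadratic form is positive definite. By (4.4), for large $s$ and some $c>0$,
$$\frac{d\mathcal G}{ds}\ge c\|w\|^2-C\int_{\mathbb T}d\,dy-C\epsilon^2 .$$
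We integrate in $s$, use (4.4) once more, and note that $\epsilon^2ds=K^2dt/\lambda$. ∎

*Proof of Theorem 1.2 (ii) and (iii).* We first check that $\beta$ is an admissible test function. By duality, (4.3) with $j=3$ gives $|\beta|\le C\langle v\rangle^3$. By (2.2), the equation for $\beta$ reads
$$\nu[M]\beta=v_1v_2+\int\Big(\frac{2\,e^{-(v_*\cdot u)^2/(2|u|^2)}}{\pi\sqrt{2\pi}\,|u|}-|u|M_*\Big)\beta_*\,dv_* .$$
The $v$-gradient of this kernel has an integrable singularity of order $|u|^{-2}$. It decays like a Gaussian in $v_*$, since $|v_*\cdot u|/|u|\ge|u|-|v|$. The function $\nu[M]$ is Lipschitz and bounded below. Hence $\nabla\beta$ has at most polynomial growth.

We test (4.2) with $\beta$. We have
$$\int\beta\,\mathcal Lh=-P_{12},\qquad\int v_2\,\partial_{v_1}\beta\,M\,dv=\eta,\qquad\Big|\int\beta\,Q(h,h)\,dv\Big|\le C|h|_4^2 .$$
Together with part (i), this yields
$$P_{12}=-(\eta+o(1))\,\epsilon-\frac d{ds}\int\beta g+O\Big(\int_{\mathbb T}|h|_4^2\,dy\Big).\tag{4.5}$$

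Since $\frac d{dt}\log\lambda=-KP_{12}/3\to0$, (2.14) gives $\mathscr D([0,t])=o(t)$. Also $\lambda\to\infty$, so the right side in Lemma 4.1 is $o(t)$. We integrate (4.5) in $s$ up to the value corresponding to $t$. As $\epsilon\,ds=K\,dt$, we obtain $\int P_{12}\,ds=-\eta Kt+o(t)$. By (4.1),
$$\lambda(t)=\frac{\eta K^2}3\,t+o(t).$$
Combined with part (i), this proves (ii).

Finally, (ii) and (2.14) show that the right side in Lemma 4.1 is $O(\log t)$. Moreover $\lambda(r)\ge cr$ for $r\ge1$ and some $c>0$. This proves (iii). ∎

## References

[1] A. Biryuk, W. Craig, V. Panferov. Strong solutions of the Boltzmann equation in one spatial dimension. *C. R. Math. Acad. Sci. Paris* 342 (2006), 843–848.

[2] A. V. Bobylev. The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules. *Soviet Sci. Rev. C Math. Phys.* 7 (1988).

[3] A. V. Bobylev, A. Nota, J. J. L. Velázquez. Self-similar asymptotics for a modified Maxwell–Boltzmann equation in systems subject to deformations. *Comm. Math. Phys.* 380 (2020).

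[4] J.-M. Bony. Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann, en dimension 1 d'espace. *Journées Équations aux dérivées partielles* (1987).

[5] T. Carleman. *Problèmes mathématiques dans la théorie cinétique des gaz.* Almqvist & Wiksell, 1957.

[6] C. Cercignani. Existence of homoenergetic affine flows for the Boltzmann equation. *Arch. Ration. Mech. Anal.* 105 (1989).

[7] C. Cercignani. A remarkable estimate for the solutions of the Boltzmann equation. *Appl. Math. Lett.* 5 (1992); Global weak solutions of the Boltzmann equation. *J. Stat. Phys.* 118 (2005).

[8] K. Dayal, R. D. James. Nonequilibrium molecular dynamics for bulk materials and nanostructures. *J. Mech. Phys. Solids* 58 (2010).

[9] L. Desvillettes, C. Villani. On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation. *Invent. Math.* 159 (2005).

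[10] G. Di Blasio. Differentiability of spatially homogeneous solutions of the Boltzmann equation in the non Maxwellian case. *Comm. Math. Phys.* 38 (1974).

[11] R. J. DiPerna, P.-L. Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. *Ann. of Math.* 130 (1989).

[12] R. Duan, S. Liu. The Boltzmann equation for uniform shear flow. *Arch. Ration. Mech. Anal.* 242 (2021).

[13] R. Duan, S. Liu. Uniform shear flow via the Boltzmann equation with hard potentials. arXiv:2210.12340.

[14] R. Duan, S. Liu, S. Shen. Global stability of the inhomogeneous sheared Boltzmann equation in torus. arXiv:2509.13921.

[15] V. S. Galkin. On a class of solutions of Grad's moment equations. *J. Appl. Math. Mech.* 22 (1958).

[16] M. P. Gualdani, S. Mischler, C. Mouhot. Factorization of non-symmetric operators and exponential H-theorem. *Mém. Soc. Math. Fr.* 153 (2017); arXiv:1006.5523.

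[17] R. D. James, A. Nota, J. J. L. Velázquez. Self-similar profiles for homoenergetic solutions of the Boltzmann equation: particle velocity distribution and entropy. *Arch. Ration. Mech. Anal.* 231 (2019).

[18] R. D. James, A. Nota, J. J. L. Velázquez. Long-time asymptotics for homoenergetic solutions of the Boltzmann equation: collision-dominated case. *J. Nonlinear Sci.* 29 (2019).

[19] M. Kac. On a characterization of the normal distribution. *Amer. J. Math.* 61 (1939).

[20] S. Kawashima. The Boltzmann equation and thirteen moments. *Japan J. Appl. Math.* 7 (1990).

[21] B. Kepka. Self-similar profiles for homoenergetic solutions of the Boltzmann equation for non-cutoff Maxwell molecules. *J. Stat. Phys.* 190 (2023).

[22] B. Kepka. Longtime behavior of homoenergetic solutions in the collision dominated regime for hard potentials. *Pure Appl. Anal.* 6 (2024).

[23] A. W. Lees, S. F. Edwards. The computer study of transport processes under extreme conditions. *J. Phys. C* 5 (1972).

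[24] S. Liu, H. Peng, J. Zou. Boltzmann equations with dilatation and shear: global well-posedness and stability. arXiv:2611.07340.

[25] C. Truesdell. On the pressures and the flux of energy in a gas according to Maxwell's kinetic theory, II. *J. Rational Mech. Anal.* 5 (1956).

[26] D. Wynter. Global well-posedness and large data estimates for the 1D Boltzmann equation. arXiv:2305.07626.

[27] Y. Zhu. Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one. arXiv:2612.02164.
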